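\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\title[The optimal kernel class for Marcinkiewicz integrals]
{The optimal kernel class for the weak type $(1,1)$ of rough Marcinkiewicz integrals in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

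\begin{document}

\begin{abstract}
The Marcinkiewicz integral $\mu_\Omega$ is known to be bounded on $L^p$, $1<p<\infty$, when $\Omega\in L(\log L)^{1/2}$, while its weak type $(1,1)$ has been available under the stronger assumption $\Omega\in L\log L$. We close this gap in the plane. We prove that $L(\log L)^{1/2}$ suffices for the weak type $(1,1)$, and that no larger rearrangement-invariant space does. As a consequence, the planar rough maximal operator $M_\Omega$ is of weak type $(1,1)$ for $\Omega\in L(\log L)^{1/2}$, which improves the 1988 theorem of Christ and Rubio de Francia in this dimension. The kernels may depend on the source point, and in that generality the exponent $\frac12$ is sharp for the maximal operator too. The proof combines the summing property of Lorentz endpoint spaces with a stopping time over rectangles of all directions and eccentricities.
\end{abstract}

\maketitle

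\section{Introduction and general overview}

Let $n\ge2$ and let $\Omega$ be a function on $\R^n$ which is homogeneous of degree zero, integrable over the unit sphere, and has mean value zero there. The \emph{Marcinkiewicz integral} with kernel $\Omega$ is the square function
\[
 \mu_\Omega f(x)=\bigg(\int_0^\infty\Big|\int_{|y|<r}\frac{\Omega(y)}{|y|^{n-1}}f(x-y)\,dy\Big|^2\frac{dr}{r^3}\bigg)^{1/2}.
\]
It was introduced by Stein~\cite{St}, who proved the endpoint estimate
\begin{equation}\label{E:weak}
 \mu_\Omega\colon L^1(\R^n)\to L^{1,\infty}(\R^n)
\end{equation}
for H\"older continuous kernels.

For kernels without any smoothness, the situation away from the endpoint is well understood. Walsh~\cite{W} showed that $\mu_\Omega$ is bounded on $L^2$ if
\begin{equation}\label{E:walsh}
 \Omega\in L(\log L)^{1/2}(S^{n-1}),
\end{equation}
and that the exponent $\frac12$ cannot be lowered. Al-Salman, Al-Qassem, Cheng and Pan~\cite{AACP} obtained boundedness on every $L^p$, $1<p<\infty$, under the same condition. At the endpoint, Fan and Sato~\cite{FS} proved \eqref{E:weak} for $\Omega\in L\log L$. Whether \eqref{E:walsh} implies \eqref{E:weak} has, as far as we know, remained open in every dimension.

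The question is tied to a classical problem on the \emph{rough maximal operator}
\[
 M_\Omega f(x)=\sup_{r>0}\frac1{r^n}\int_{|y|<r}|\Omega(y)f(x-y)|\,dy,
\]
for which no cancellation is assumed. Stein asked whether $M_\Omega$ is of weak type $(1,1)$ for every integrable $\Omega$. Following Christ~\cite{C}, Christ and Rubio de Francia~\cite{CR} proved this for $\Omega\in L\log L$. There are also sufficient conditions that take the geometry of $\Omega$ into account, such as the entropy condition of R.~Fefferman~\cite{F} and the recent one of Chen and Ji~\cite{CJ}, based on Hausdorff content. We are not aware of any earlier result covering $L(\log L)^\alpha$ for some $\alpha<1$. Since $M_\Omega$ is dominated by a Marcinkiewicz integral and the Hardy--Littlewood maximal operator, a positive answer to the question above has to pass this threshold.

In this paper we settle the question for $n=2$. We prove that \eqref{E:walsh} implies \eqref{E:weak}, as well as the weak type $(1,1)$ of $M_\Omega$ (Theorem~\ref{T:main} and Corollary~\ref{C:convolution}). Conversely, every rearrangement-invariant space of kernels for which \eqref{E:weak} holds is contained in $L(\log L)^{1/2}$ (Theorem~\ref{T:optimal} and Corollary~\ref{C:optimal}). This converse is not a consequence of the $L^2$ theory, because $\mu_\Omega$ can be bounded on $L^2$ without being of weak type $(1,1)$ (Example~\ref{X:L2}). Our estimates allow the kernel to change measurably with the source point. For such kernels, the exponent $\frac12$ is sharp also for the maximal operator (Theorem~\ref{T:variable}).

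Our starting point is an idea from the work of Mihula, Pick and Schikorra~\cite{MPS} on the non-improvability of endpoint estimates. They exploit the \emph{summing property} of a Lorentz endpoint space $\Lambda_\varphi$: the norm of a function is exactly the sum of the norms of its layers. If the target is normable, an estimate for characteristic functions therefore extends to all of $\Lambda_\varphi$. We apply this idea to the kernel instead of the function $f$. Indeed, $L(\log L)^{1/2}$ is the Lorentz endpoint space with $\varphi(t)=t\sqrt{\log(e/t)}$.

Two obstacles have to be overcome. The known estimate for a single layer $\chi_E$ has size $|E|\log(e/|E|)$ instead of $\varphi(|E|)$, and the target $L^{1,\infty}$ is not normable. We deal with both by giving each layer the weight $\sqrt{\log(e/|E|)}$ and running one stopping time for all the layers together. It selects rectangles of arbitrary direction and eccentricity, and the summing property bounds their total area. Outside the enlarged rectangles we work in a Hilbert space, where a layer costs its entropy divided by its weight. This is again at most a multiple of $\varphi(|E|)$, and the balance of the two costs explains the exponent~$\frac12$.

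Several other ingredients have a history. Proving weak type bounds through $L^2$ estimates off an exceptional set is the method of \cite{C,CR,Se}. Exceptional sets larger than the Calder\'on--Zygmund one, built by stopping times, appear in \cite{C,STW}. The bounded overlap of planar frequency sectors is the mechanism of \cite{Co,NSW}. We treat the radius as a time variable, as is done for velocity averages~\cite{GLPS}. The last example iterates a Perron tree in the form given by Keich~\cite{K}.

Let us finally delimit what is proved. The overlap property just mentioned fails for $n\ge3$, and we claim nothing there. Nor do we answer Stein's question on $M_\Omega$. Theorem~\ref{T:variable} shows that any further lowering of the exponent for $M_\Omega$ must use the fact that the kernel is the same at all points.

\section{Results and proofs}

From now on $n=2$, and kernels are real-valued. We write $a\lesssim b$ if $a\le Cb$ with an absolute constant $C$. The circle is identified with $\T=\R/\Z$ through $e_\theta=(\cos2\pi\theta,\sin2\pi\theta)$, and $e_\theta^\perp=e_{\theta+1/4}$. Lebesgue measure is denoted by $|\cdot|$, the nonincreasing rearrangement of $\Omega$ by $\Omega^*$, and $\|u\|_{1,\infty}=\sup_{\lambda>0}\lambda|\{|u|>\lambda\}|$.

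The function $\varphi(t)=t\sqrt{\log(e/t)}$ is increasing and concave on $[0,1]$. The corresponding Lorentz endpoint space $\Lambda$ over $\T$ has the norm
\begin{equation}\label{E:summing}
 \|\Omega\|_\Lambda=\int_0^1\Omega^*\,d\varphi=\int_0^\infty\varphi(|\{|\Omega|>s\}|)\,ds .
\end{equation}
The second equality is the summing property. One has $\|\Omega\|_1\le\|\Omega\|_\Lambda$ and $\Lambda=L(\log L)^{1/2}(\T)$, see \cite[Chapter~4, Section~6]{BS}.

\begin{definition}
For a Borel function $F\in L^1(\R^2\times\T)$ and $r>0$, set
\[
 A_rF(x)=\int_0^1\!\int_\T F(x-rte_\theta,\theta)\,d\theta\,dt,
\]
and define $B_rF$ in the same way, with $t$ restricted to $[\frac12,1]$. Further, put
\[
 \G F=\Big(\int_0^\infty|A_rF|^2\,\frac{dr}r\Big)^{1/2},\quad
 \M F=\sup_{r>0}A_r|F|,\quad
 \|F\|_{L^1(\Lambda)}=\int_{\R^2}\|F(y,\cdot)\|_\Lambda\,dy .
\]
\end{definition}

If $F(y,\theta)=f(y)\Omega(\theta)$, polar coordinates give
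\begin{equation}\label{E:tensor}
 \mu_\Omega f=2\pi\,\G F\qquad\text{and}\qquad M_\Omega f\le2\pi\,\M F .
\end{equation}

The letter $I$ is reserved for dyadic arcs of $\T=[0,1)$, including $\T$ itself. The halves of $I$ are $I_\pm$, and $e_I$ is the vector $e_\theta$ at its midpoint. For a measurable set $E\subseteq\T$, put
\[
 h_I=|I|^{-1}(\chi_{I_-}-\chi_{I_+}),\qquad c_I(E)=|E\cap I_-|-|E\cap I_+| .
\]
Then $\chi_E-|E|=\sum_Ic_I(E)h_I$ in $L^1(\T)$, the series being summed by generations. With the convention $0/0=0$, we have the entropy bound
\begin{equation}\label{E:entropy}
 \sum_I\frac{c_I(E)^2}{|E\cap I|}\le2|E|\log\frac1{|E|}.
\end{equation}
Indeed, the numbers $s_k=\sum_{|I|=2^{-k}}|E\cap I|\log(|E\cap I|/|I|)$ are nonpositive, and $s_0=|E|\log|E|$. Pinsker's inequality $p\log(2p)+(1-p)\log(2-2p)\ge\frac12(2p-1)^2$ shows that the $k$th generation contributes at most $2(s_{k+1}-s_k)$ to the sum.

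\begin{definition}
Let $L_I$ be the linear map $L_Ix=x_1e_I+|I|x_2e_I^\perp$. For $j\in\Z$, let $\RR_{I,j}$ be the family of images under $L_I$ of the half-open dyadic squares of side $2^j$. Let $\E_{I,j}$ be the operator of averaging over the rectangles of $\RR_{I,j}$, and put
\[
 \Delta_{I,j}=\E_{I,j}-\E_{I,j+1},\qquad \|v\|_{I,j}^2=\sum_{R\in\RR_{I,j}}|R|\sup_R|v|^2 .
\]
\end{definition}

For $\theta\in I$ we have $|e_\theta-e_I|\le\pi|I|$, and so $|L_I^{-1}e_\theta|\le4$. Writing $9R$ for the concentric dilate of $R$, we get
\begin{equation}\label{E:stay}
 y+te_\theta\in9R\quad\text{if }y\in R\in\RR_{I,j},\ \theta\in I,\ 0\le t\le2^j .
\end{equation}

\subsection{An embedding for all directions and scales}

Fix $\rho\in C_c^\infty(\frac14,2)$ with $\rho=1$ on $[\frac12,1]$. For $g\in L^2(\R^2\times\R)$, define
\[
 T_{I,j}g(y)=\int_\R\rho(r)\int_{1/2}^1\int_\T h_I(\theta)\,g(y+2^jrte_\theta,r)\,d\theta\,dt\,dr .
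\]
The next lemma says that different arcs $I$ see essentially different frequencies of $g$. The integration in $r$ compensates for the sharp cutoff in $t$.

\begin{lemma}\label{L:single}
The functions $T_{I,j}g$ are continuous and square integrable, and
\[
 \sum_I\|\Delta_{I,j+m}T_{I,j}g\|_{I,j}^2\lesssim2^{-|m|/4}\|g\|_2^2\quad\text{for all }j,m\in\Z .
\]
\end{lemma}

\begin{proof}
By dilation we may take $j=0$. For a fixed $I$, let $\tilde g(x,r)=g(L_Ix,r)$ and $v=(T_{I,0}g)\circ L_I$. This substitution turns $\RR_{I,m}$ into the standard dyadic grid, and $\|\cdot\|_{I,0}$ into $|I|^{1/2}\|\cdot\|_*$, where $\|v\|_*^2=\sum_Q\sup_Q|v|^2$ and $Q$ runs over the dyadic unit squares. Also, $\|g\|_2=|I|^{1/2}\|\tilde g\|_2$. We have
\[
 v(y)=\int\rho(r)\int\kappa_r(x)\tilde g(y+x,r)\,dx\,dr ,
\]
where $\kappa_r(x)=\mp(2\pi r|L_Ix|)^{-1}$ on $\{rtL_I^{-1}e_\theta:\frac12\le t\le1,\ \theta\in I_\pm\}$, and $\kappa_r=0$ elsewhere. Thus $\kappa_r$ has mean zero and is supported in $\{|x|\le8\}$. The boundaries of the two regions have bounded length, because $|\partial_\theta L_I^{-1}e_\theta|\le2\pi/|I|$. Hence $\kappa_r$ is bounded in $L^\infty\cap BV$, uniformly in $I$ and $r\in[\frac14,2]$. It follows that
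\begin{equation}\label{E:kappa}
 \|\kappa_r(\cdot-y)-\kappa_r\|_2^2\lesssim|y|,\qquad \|x^\alpha\kappa_r\|_{H^{1/3}}\lesssim1\quad\text{for }|\alpha|\le2 .
\end{equation}
In particular, $v$ is continuous and belongs to $L^2$.

\emph{Step 1.} We claim that
\begin{equation}\label{E:decay}
 \|\Delta_{I,m}T_{I,0}g\|_{I,0}\lesssim2^{-|m|/2}\|g\|_2 .
\end{equation}
If $m<0$, then by \eqref{E:kappa} the oscillation of $v$ on a dyadic subsquare of side $2^{m+1}$ of a unit square $Q$ is $\lesssim2^{m/2}\|\tilde g\|_{L^2(17Q\times\R)}$. If $m\ge0$ and $Q$ has side $2^m$ or $2^{m+1}$, then $\kappa_r*\chi_Q$ is bounded and vanishes outside the $8$-neighborhood of $\partial Q$. Therefore $|Q|^{-1}|\int_Qv|^2\lesssim2^{-m}\|\tilde g\|^2_{L^2(17Q\times\R)}$. In both cases, summation over $Q$ gives \eqref{E:decay}.

\emph{Step 2.} Let $d(u,\tau)=\min\{|\tau+u|,|\tau+u/2|\}$. For $(\xi,\tau)\in\R^2\times\R$, write $\delta=|I||\xi|$ and
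\[
 W_I(\xi,\tau)=\frac{\min\{1,\delta\}}{(1+\delta+|\xi\cdot e_I|)^{1/3}}\Big(1+\frac{d(\xi\cdot e_I,\tau)}{1+\delta}\Big)^{-1}.
\]
We claim that
\begin{equation}\label{E:weight}
 \|T_{I,0}g\|_{I,0}\lesssim\|W_I\widehat g\|_2 .
\end{equation}
Let $\eta=L_I^{T}\xi$, so that $\eta_1=\xi\cdot e_I$ and $|\eta_2|\le\delta\le|\eta|$, and abbreviate $d=d(\eta_1,\tau)$. Up to a constant factor, $\widehat v(\eta)$ equals $\int a(\eta,\tau)\widehat{\tilde g}(\eta,\tau)\,d\tau$, where
\[
 a(\eta,\tau)=\int\rho(r)e^{ir\tau}\,\widehat{\kappa_r}(-\eta)\,dr=\int_\T h_I(\theta)\,b(\xi\cdot e_\theta,\tau)\,d\theta .
\]
Here, in terms of the Schwartz function $\Psi(s)=\int\rho(r)(ir)^{-1}e^{irs}\,dr$,
\[
 b(u,\tau)=\int_{1/2}^1\Psi'(\tau+tu)\,dt=\frac{\Psi(\tau+u)-\Psi(\tau+u/2)}u .
\]
Using the first expression for $|u|\le1$ and the second for $|u|>1$, we obtain
\[
 |b|+|\partial_ub|\lesssim(1+|u|)^{-1}(1+d(u,\tau))^{-4}.
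\]
Recall that $|\xi\cdot e_\theta-\eta_1|\le\pi\delta$ on $I$. If $\delta\le1$, we use $\int h_I=0$ and the bound for $\partial_ub$. If $\delta>1$ and $d\ge8\delta$, we use the bound for $b$. In both cases
\[
 |a|\lesssim\delta(1+|\eta_1|)^{-1}(1+d)^{-4}\qquad\text{and}\qquad1+\delta\le2(1+d),
\]
whence
\[
 \frac{|a|}{W_I}\lesssim(1+|\eta_1|)^{-2/3}(1+d)^{-8/3}\lesssim(1+|\eta_1|)^{-2/3}(1+|\eta_2|)^{-1}(1+d)^{-1}.
\]
In the remaining case, $\delta>1$ and $d<8\delta$, we have $W_I^{-1}\lesssim(1+|\eta|)^{1/3}$. Let $q$ run over the dyadic unit squares of the $\eta$-plane. Plancherel's theorem in $\tau$, the embedding $H^2(q)\subset L^\infty(q)$ and \eqref{E:kappa} yield
\[
 \sum_q\sup_{\eta\in q}(1+|\eta|)^{2/3}\int|a|^2\,d\tau\lesssim\int\rho(r)^2\sum_{|\alpha|\le2}\|x^\alpha\kappa_r\|_{H^{1/3}}^2\,dr\lesssim1 .
\]
Altogether, the numbers $\beta_q=\sup_{\eta\in q}\int|a/W_I|^2\,d\tau$ satisfy $\sum_q\beta_q\lesssim1$.

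Now let $\widehat{v_q}=\chi_q\widehat v$. After a modulation, all derivatives of $v_q$ up to order two have $L^2$ norm $\lesssim\|v_q\|_2$, so the same embedding gives $\|v_q\|_*\lesssim\|v_q\|_2$. Hence
\[
 \|v\|_*\lesssim\sum_q\|\widehat v\|_{L^2(q)}\lesssim\sum_q\beta_q^{1/2}\|W_I\widehat{\tilde g}\|_{L^2(q\times\R)}\lesssim\|W_I\widehat{\tilde g}\|_2 ,
\]
which is \eqref{E:weight}.

\emph{Step 3.} We show that
\begin{equation}\label{E:overlap}
 \sum_IW_I(\xi,\tau)^{3/2}\lesssim1 .
\end{equation}
Fix $\xi\ne0$ and a generation $|I|=2^{-k}$, so that $\delta=2^{-k}|\xi|$. Put $\zeta=\xi/(1+\delta)$ and
\[
 \phi(u)=(1+|u|)^{-1/2}\big(1+d(u,\tau/(1+\delta))\big)^{-3/2}.
\]
Then $\int_\T\phi(\zeta\cdot e_\theta)\,d\theta\lesssim|\zeta|^{-1}$. This is trivial for $|\zeta|\le10$. Otherwise, for $l\in\Z$, the set $\{\theta:l\le\zeta\cdot e_\theta<l+1\}$ has measure $\lesssim|\zeta|^{-1}$ if $|l|\le|\zeta|/2$, and $\lesssim|\zeta|^{-1/2}$ in any case. Its measure multiplied by $(1+|l|)^{-1/2}$ is thus $\lesssim|\zeta|^{-1}$, and the second factor of $\phi$ has a bounded sum over $\Z$.

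As $|\zeta||I|\le1$, the function $\phi(\zeta\cdot e_\theta)$ is comparable to $\phi(\zeta\cdot e_I)$ on $I$. Consequently,
\begin{align*}
 \sum_{|I|=2^{-k}}W_I^{3/2}&=\frac{\min\{1,\delta\}^{3/2}}{(1+\delta)^{1/2}}\sum_{|I|=2^{-k}}\phi(\zeta\cdot e_I)\\
 &\lesssim\frac{\min\{1,\delta\}^{3/2}(1+\delta)^{1/2}}{\delta}\lesssim\min\{\delta,\delta^{-1}\}^{1/2},
\end{align*}
and summation in $k$ proves \eqref{E:overlap}.

\emph{Step 4.} For each $I$, split $\widehat g$ according to whether $W_I^2>2^{-|m|}$ or not. Apply \eqref{E:decay} to the first part. To the second part apply \eqref{E:weight} and the inequality $\|\Delta_{I,m}u\|_{I,0}\le2\|u\|_{I,0}$. This gives
\[
 \|\Delta_{I,m}T_{I,0}g\|_{I,0}^2\lesssim\int\min\{W_I^2,2^{-|m|}\}|\widehat g|^2\le2^{-|m|/4}\int W_I^{3/2}|\widehat g|^2 ,
\]
and \eqref{E:overlap} completes the proof.
\end{proof}

\begin{proposition}\label{P:embedding}
Let $i$ and $j$ range over the integers of a finite interval $[j_0,j_1]$. Let $\nu_{I,i}$ be Borel measures on $\R^2$ such that
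\begin{equation}\label{E:carleson}
 \sum_{i\le j}\nu_{I,i}(R)\le|R|\quad\text{for all $I$, $j$ and $R\in\RR_{I,j}$.}
\end{equation}
Then, for all $g_j\in L^2(\R^2\times\R)$,
\[
 \sum_I\sum_i\int\Big|\sum_{j\ge i}T_{I,j}g_j\Big|^2\,d\nu_{I,i}\lesssim\sum_j\|g_j\|_2^2 .
\]
\end{proposition}

\begin{proof}
Fix $I$. We use Carleson's lemma: if each $u_i\ge0$ is constant on the rectangles of $\RR_{I,i}$, then
\begin{equation}\label{E:carleson-lemma}
 \sum_i\int u_i\,d\nu_{I,i}\le\int\sup_iu_i\,dx .
\end{equation}
To see this, apply \eqref{E:carleson} to the maximal elements among the rectangles $R\in\RR_{I,i}$ on which $u_i>\lambda$, and integrate in $\lambda$.

Fix also $m\in\Z$, and put $m_\pm=\max\{\pm m,0\}$, $d_j=\Delta_{I,j+m}T_{I,j}g_j$ and $V=\sum_jd_j$. With $d_j=0$ for $j>j_1$, we have
\[
 \sum_{j\ge i}d_j=\E_{I,i+m_+}V+\sum_{0\le p<m_-}d_{i+p}.
\]
By \eqref{E:carleson-lemma}, Doob's inequality and orthogonality,
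\[
 \sum_i\int|\E_{I,i+m_+}V|^2\,d\nu_{I,i}\le4\|V\|_2^2\le4\sum_j\|d_j\|_{I,j}^2 .
\]
By \eqref{E:carleson}, $\int|d_{i+p}|^2\,d\nu_{I,i}\le\|d_{i+p}\|_{I,i+p}^2$. Hence
\[
 \sum_i\int\Big|\sum_{j\ge i}d_j\Big|^2d\nu_{I,i}\le(2+|m|)^2\sum_j\|d_j\|_{I,j}^2 .
\]
By Lemma~\ref{L:single}, the sum of the right-hand sides over $I$ is $\lesssim(2+|m|)^22^{-|m|/4}\sum_j\|g_j\|_2^2$. Every continuous $u\in L^2$ satisfies $u=\sum_m\Delta_{I,j+m}u$ at each point, so the assertion follows from Minkowski's inequality in $m$.
\end{proof}

\subsection{Weak type estimates for kernels in the Lorentz endpoint space}

We come to the principal result.

\begin{theorem}\label{T:main}
Let $\|F\|_{L^1(\Lambda)}<\infty$. Then
\begin{equation}\label{E:main-M}
 \|\M F\|_{1,\infty}\lesssim\|F\|_{L^1(\Lambda)} .
\end{equation}
If moreover $\int_\T F(y,\theta)\,d\theta=0$ for a.e.\ $y$, then
\begin{equation}\label{E:main-G}
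 \|\G F\|_{1,\infty}\lesssim\|F\|_{L^1(\Lambda)} .
\end{equation}
\end{theorem}

\begin{proof}
We begin with \eqref{E:main-G}. Since $A_r=\sum_{m\ge0}2^{-m}B_{2^{-m}r}$, Minkowski's inequality gives $(\G F)^2\le8\sum_{j\in\Z}\int_{1/2}^1|B_{2^jr}F|^2\,dr$. By homogeneity and monotone convergence, it is enough to prove that
\begin{equation}\label{E:goal}
 \Big|\Big\{\sum_{j=j_0}^{j_1}\int_{1/2}^1|B_{2^jr}F|^2\,dr>1\Big\}\Big|\lesssim\|F\|_{L^1(\Lambda)}
\end{equation}
for all integers $j_0\le j_1$. Below, $j$ always lies in $[j_0,j_1]$.

\emph{Step 1: the layers.} For $z=(y,s)\in\R^2\times\R$, let $E_z=\{\theta:\sgn(s)F(y,\theta)>|s|\}$. We consider only those $z$ for which $|E_z|>0$, and set
\[
 w_z=\sqrt{\log(e/|E_z|)},\qquad n_z=\lceil3w_z^2\rceil\le4w_z^2,\qquad f(y)=\int_\R w_z|E_z|\,ds .
\]
Then $F(y,\cdot)=\int\sgn(s)\chi_{E_z}\,ds$ almost everywhere, and the summing property \eqref{E:summing} gives
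\begin{equation}\label{E:f}
 \|f\|_1\le2\|F\|_{L^1(\Lambda)} .
\end{equation}
Let $\mathfrak m$ be the measure $w_z\,dz\,d\theta$ on the set of pairs $(z,\theta)$ with $\theta\in E_z$. Its total mass is $\|f\|_1$.

Let $\sigma(y)$ be the least integer $\sigma\ge j_0$ such that $\int_Qf\le|Q|$ for all dyadic squares $Q\ni y$ of side at least $2^\sigma$. Then
\begin{equation}\label{E:CZ}
 \int_{Q\cap\{\sigma\le l\}}f\le|Q|\quad\text{for every dyadic square $Q$ of side $2^l$, $l\in\Z$.}
\end{equation}
We call $z$ \emph{young at $j$} if $\sigma(y)\le j<\sigma(y)+n_z$, and \emph{old at $j$} if $j\ge\sigma(y)+n_z$.

\emph{Step 2: old layers do not concentrate.} We claim that
\begin{equation}\label{E:old}
 \mathfrak m\{(z,\theta):y\in R,\ \theta\in I,\ z\text{ old at }j\}\lesssim|R|\quad\text{for }R\in\RR_{I,j}.
\end{equation}
Let $|I|=2^{-k}$, so that $|R|=4^j2^{-k}$. For $0\le p\le k$, the rectangle $R$ is covered by $\lesssim2^p$ dyadic squares of side $2^{j-p}$. By \eqref{E:CZ},
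\[
 \int_{R\cap\{\sigma\le j-p\}}f\lesssim4^j2^{-p}.
\]
With $p=k$, this takes care of the pairs with $\sigma(y)\le j-k$. If $z$ is old at $j$ and $\sigma(y)=j-p$ with $p<k$, then $p\ge3w_z^2$, whence $|E_z|\ge2^{-p/2}$ and $|E_z\cap I|\le2^{p/2-k}|E_z|$. These pairs contribute $\lesssim\sum_p2^{p/2-k}4^j2^{-p}\lesssim|R|$.

\emph{Step 3: the stopping time.} We run through the stages $j=j_1,j_1-1,\dots,j_0$, in this order. At stage $j$ we examine, one after another, the countably many couples $(I,R)$ with $R\in\RR_{I,j}$. Consider the pairs $(z,\theta)$ which have not yet been removed and for which $y\in R$, $\theta\in I$ and $z$ is young at $j$. If their $\mathfrak m$-measure exceeds $|R|$, we \emph{select} $R$ and \emph{remove} all these pairs. Otherwise we do nothing.

The removed sets are disjoint, so the areas of the selected rectangles add up to at most $\|f\|_1$. Let $X$ be the union of the sets $9R$, with $R$ selected, and of the sets $3Q$, with $Q$ a maximal dyadic square such that $\int_Qf>|Q|$. Then
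\begin{equation}\label{E:X}
 |X|\le90\|f\|_1 .
\end{equation}
Put $i(z,\theta)=j+1$ if $(z,\theta)$ is removed at stage $j$, and $i(z,\theta)=\sigma(y)$ if it is never removed. The sets $E_{z,i}=\{\theta\in E_z:i(z,\theta)=i\}$, where $\sigma(y)\le i\le\sigma(y)+n_z$, partition $E_z$.

Suppose that $i(z,\theta)\le j$. Then either $z$ is old at $j$, or $z$ is young at $j$ and the pair has survived stage $j$. Thus \eqref{E:old} and the selection rule show that the measures
\[
 \nu_{I,i}(S)=\int_{S\times\R}w_z|E_{z,i}\cap I|\,dz,\qquad j_0\le i\le j_1,
\]
satisfy \eqref{E:carleson} up to an absolute constant.

For each $j$ we write $F=F_j^1+F_j^2+F_j^3$, where
\begin{align*}
 F_j^1(y,\cdot)&=\int\sgn(s)\sum_{i>j}\chi_{E_{z,i}}\,ds,\\
 F_j^2(y,\cdot)&=\int\sgn(s)\sum_{i\le j}\big(\chi_{E_{z,i}}-|E_{z,i}|\big)\,ds,\\
 F_j^3(y,\cdot)&=\int\sgn(s)\sum_{i\le j}|E_{z,i}|\,ds .
\end{align*}
For $r\le1$, the function $B_{2^jr}F_j^1$ vanishes outside $X$. Indeed, let $i(z,\theta)>j$ and $0\le t\le2^j$. If the pair was removed, this happened at a stage $\ge j$, and $y+te_\theta\in X$ by \eqref{E:stay}. If it was not, then $\sigma(y)>j\ge j_0$. The dyadic square $Q\ni y$ of side $2^{\sigma(y)-1}\ge2^j$ is then one of the maximal squares above, and $y+te_\theta\in3Q$.

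In view of \eqref{E:f}, \eqref{E:X} and Chebyshev's inequality, \eqref{E:goal} will follow from
\begin{equation}\label{E:L2}
 \sum_j\int_{1/2}^1\|B_{2^jr}F_j^l\|_2^2\,dr\lesssim\|f\|_1\quad\text{for }l=2,3 .
\end{equation}

\emph{Step 4: the estimate for $l=2$.} At most $n_z+1$ of the sets $E_{z,i}$ are nonempty. By \eqref{E:entropy} and Jensen's inequality,
\begin{equation}\label{E:cost}
 \sum_i\sum_I\frac{c_I(E_{z,i})^2}{w_z|E_{z,i}\cap I|}\le\frac{2|E_z|}{w_z}\log\frac{n_z+1}{|E_z|}\lesssim w_z|E_z| .
\end{equation}
Let $g_j\in C_c^\infty(\R^2\times(\frac12,1))$. We expand $\chi_{E_{z,i}}-|E_{z,i}|$ into its Haar series, whose partial sums have $L^1$ norm at most $2|E_{z,i}|$. Dominated convergence gives
\[
 \Big|\sum_j\iint B_{2^jr}F_j^2(x)\,g_j(x,r)\,dx\,dr\Big|\le\int\sum_{i\le j_1}\sum_I|c_I(E_{z,i})|\Big|\sum_{j\ge i}T_{I,j}g_j(y)\Big|\,dz .
\]
By the Cauchy--Schwarz inequality, \eqref{E:cost} and Proposition~\ref{P:embedding}, the right-hand side is
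\[
 \lesssim\|f\|_1^{1/2}\Big(\sum_I\sum_i\int\Big|\sum_{j\ge i}T_{I,j}g_j\Big|^2d\nu_{I,i}\Big)^{1/2}\lesssim\|f\|_1^{1/2}\Big(\sum_j\|g_j\|_2^2\Big)^{1/2}.
\]
Duality yields \eqref{E:L2} for $l=2$.

\emph{Step 5: the estimate for $l=3$.} The function $F_j^3$ does not depend on $\theta$, and it vanishes where $\sigma(y)>j$. The mean value condition reads $\int\sgn(s)|E_z|\,ds=0$, so that $F_j^3(y)=-\int\sgn(s)\sum_{i>j}|E_{z,i}|\,ds$. Old layers do not contribute to the last sum. Denoting by $Y_j$ the set of all $z$ young at $j$, we get
\[
 |F_j^3(y)|\le\int\chi_{Y_j}(z)|E_z|\,ds .
\]
On functions of $y$ alone and for $r\in[\frac12,1]$, $B_{2^jr}$ is the convolution with a kernel $\lesssim4^{-j}\chi_{\{|x|\le2^j\}}$. Therefore
\[
 \|B_{2^jr}F_j^3\|_2^2\lesssim4^{-j}\int_{Y_j}\int_{Y_j}\chi_{\{|y-y'|\le2^{j+1}\}}|E_z||E_{z'}|\,dz'\,dz .
\]
By symmetry, we may restrict the integral to $w_{z'}\ge w_z$ at the cost of a factor $2$. There $|E_{z'}|\le w_z^{-1}w_{z'}|E_{z'}|$, and \eqref{E:CZ} bounds the whole expression by a multiple of $\int_{Y_j}w_z^{-1}|E_z|\,dz$. Each $z$ belongs to at most $n_z\le4w_z^2$ of the sets $Y_j$. Summation in $j$ thus gives \eqref{E:L2} for $l=3$, and \eqref{E:main-G} is proved.

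\emph{Step 6: the maximal operator.} Let $F\ge0$ and $\bar F(y)=\int_\T F(y,\theta)\,d\theta$. Then $\|F-\bar F\|_{L^1(\Lambda)}\le2\|F\|_{L^1(\Lambda)}$. On functions of $y$ alone, $A_r$ is the convolution with a radially decreasing kernel of integral one. So $A_r\bar F\le M\bar F$, where $M$ is the Hardy--Littlewood maximal operator. For $r\le t\le2r$ we have
\[
 A_rF\le2A_tF\le2|A_t(F-\bar F)|+2M\bar F .
\]
Averaging in $t$ gives $\M F\lesssim\G(F-\bar F)+M\bar F$, and \eqref{E:main-M} follows.
\end{proof}

Owing to \eqref{E:tensor}, the theorem contains the estimates announced in the introduction.

\begin{corollary}\label{C:convolution}
Let $\Omega\in L(\log L)^{1/2}(S^1)$ and $f\in L^1(\R^2)$. Then
\[
 \|M_\Omega f\|_{1,\infty}\lesssim\|\Omega\|_\Lambda\|f\|_1 .
\]
If $\Omega$ has mean value zero, then also $\|\mu_\Omega f\|_{1,\infty}\lesssim\|\Omega\|_\Lambda\|f\|_1$.
\end{corollary}

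\subsection{Optimality of the class of kernels}

We now show that nothing is lost by summing over the layers. When layers of very different sizes are placed in different directions, their contributions to the weak type constant do add up.

\begin{theorem}\label{T:optimal}
Let $\psi\in L^1(\T)\setminus\Lambda$. Then there is $\omega\ge0$ with $\omega^*\le\psi^*$ such that, for $\Omega=\omega-\int_\T\omega$, the operator $\mu_\Omega$ is not of weak type $(1,1)$.
\end{theorem}

\begin{proof}
Let $t_k=2^{-4^k}$ and $p_k=\min\{1,2^k\int_{t_{k+1}}^{t_k}\psi^*\}$. Since $\varphi'\lesssim2^k$ on $(t_{k+1},t_k)$, we have $\sum p_k=\infty$. Let $k_0$ be a large absolute constant. Choose a set $\K$ of integers $k\ge k_0$, all of the same parity, such that $p_k\ge2^{-k}$ on $\K$ and $\sum_{k\in\K}p_k=\infty$. All indices $k,l,q$ below belong to $\K$.

Let $\theta_k=2^{-k}$ and $J_k=\theta_k+(t_{k+1},t_k)$. On $J_k$, put $\omega(\theta_k+t)=\gamma_k\psi^*(t)$, where $\gamma_k\in(0,1]$ is determined by
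\[
 m_k:=\int_{J_k}\omega=2^{-k}p_k .
\]
Elsewhere put $\omega=0$. Then $\omega^*\le\psi^*$ and $\int\omega\le1$.

Let $\lambda\ge16$. Take a finite set $\K'\subset\K\cap[\lambda,\infty)$ with $\sum_{\K'}p_k\ge\lambda$. Set $H_k=\lceil\lambda/p_k\rceil$ for $k\in\K'$, and $H_k=1$ otherwise. Then
\begin{equation}\label{E:H}
 H_k\le4^k,\qquad\sum_{k\in\K}m_kH_k\le\lambda,\qquad\sum_{k\in\K'}H_k^{-1}\ge\tfrac12 .
\end{equation}
The Fej\'er kernel $\Phi_H(s)=\sum_{|n|<H}(1-|n|/H)e^{ins}$ is nonnegative, and $\Phi_H(s)\ge H/2$ when $\dist(s,2\pi\Z)\le1/H$. Given phases $\alpha_k\in[0,2\pi)$, define
\[
 \xi_k=t_k^{-1/2}e_{\theta_k}^\perp,\qquad f_k(x)=\Phi_{H_k}(\xi_k\cdot x+\alpha_k),\qquad f=\prod_{k\in\K}f_k .
\]
Note that $f_k=1$ for $k\notin\K'$. For fixed $x$ and $r$, write $[u]_\theta=\int_0^1u(x-rte_\theta)\,dt$. An exponential $u$ of frequency $\xi$ satisfies $|[u]_\theta|\le\min\{1,2/(r|\xi\cdot e_\theta|)\}$.

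Let $\theta\in J_l$, and expand $f-f_l$ into exponentials with frequencies $\xi=\sum n_k\xi_k$. In each term there is a largest $q\ne l$ with $n_q\ne0$. We have $|\xi_q\cdot e_\theta|\ge2^{-q}t_q^{-1/2}$. The indices below $q$ contribute at most $q4^qt_q^{-1/32}$ to $|\xi\cdot e_\theta|$, and the index $l$ contributes at most $2\pi4^lt_l^{1/2}\le1$. Hence $|\xi\cdot e_\theta|\ge t_q^{-1/4}$. The moduli of the coefficients belonging to a given $q$ add up to at most $4^{q^2}H_l$. Summing in $q$, we get
\begin{equation}\label{E:cross}
 |[f]_\theta-[f_l]_\theta|\lesssim H_l/r\quad\text{for }\theta\in J_l .
\end{equation}
Likewise, a term of $f-1$ with largest index $q$ has $|\xi|\ge t_q^{-1/4}$. As $\int_\T|\xi\cdot e_\theta|^{-1/2}\,d\theta\lesssim|\xi|^{-1/2}$, it follows that
\begin{equation}\label{E:mean}
 \int_\T|[f]_\theta-1|\,d\theta\lesssim r^{-1/2}.
\end{equation}

Suppose now that $k\in\K'$,
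\begin{equation}\label{E:stripe}
 \dist(\xi_k\cdot x+\alpha_k,2\pi\Z)\le\frac1{2H_k},
\end{equation}
and $t_k^{-1/3}\le r\le t_k^{-2/5}$. We estimate $[f_l]_\theta$ for $\theta\in J_l$. If $l<k$, then $l\le k-2$ and $|\xi_l\cdot e_\theta|\ge t_{l+1}\ge t_k^{1/4}$, so that $|[f_l]_\theta-1|\le2H_lt_k^{1/12}$. If $l=k$, then $r|\xi_k\cdot e_\theta|\le2\pi t_k^{1/10}\le1/(2H_k)$, so that $[f_k]_\theta\ge H_k/2$. If $l>k$, we only use $[f_l]_\theta\ge0$. Together with \eqref{E:H}--\eqref{E:mean}, this gives
\[
 \int_\T\Omega\,[f]_\theta\,d\theta=\int_\T\Omega\,([f]_\theta-1)\,d\theta\ge\frac{m_kH_k}2-\sum_{l\ge k}m_l-C\lambda t_k^{1/12}\ge\frac{2^{-k}\lambda}4 .
\]
The admissible radii have $dr/r$-measure $4^k(\log2)/15$. Let $D$ be a disc whose radius exceeds $t_k^{-1}$ for all $k\in\K'$. We have shown that $\mu_\Omega(f\chi_{2D})(x)\gtrsim\lambda$ at each $x\in D$ which satisfies \eqref{E:stripe} for some $k\in\K'$.

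Finally, choose the phases independently and uniformly. For each $x$, the expectation of $f(x)$ is $1$. By \eqref{E:H}, the probability that \eqref{E:stripe} holds for some $k\in\K'$ is at least $1-e^{-1/(4\pi)}$. If $\mu_\Omega$ were of weak type $(1,1)$ with constant $N$, taking expectations would give $\lambda|D|\lesssim N|2D|$. This is impossible, since $\lambda$ is arbitrary.
\end{proof}

\begin{corollary}\label{C:optimal}
Let $X\subseteq L^1(S^1)$ be a rearrangement-invariant quasi-Banach lattice. Then $\mu_\Omega$ is of weak type $(1,1)$ for every $\Omega\in X$ of mean value zero if and only if $X\subseteq L(\log L)^{1/2}(S^1)$.
\end{corollary}

\begin{proof}
Sufficiency is Corollary~\ref{C:convolution}. If $\psi\in X\setminus\Lambda$, then $X$ contains the characteristic function of some arc, hence all constants. It also contains the function $\omega$ of Theorem~\ref{T:optimal}, and therefore $\Omega$.
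\end{proof}

\begin{example}\label{X:L2}
There is $\Omega\in L^1(S^1)$ of mean value zero such that $\mu_\Omega$ is bounded on $L^2(\R^2)$ but is not of weak type $(1,1)$.
\end{example}

\begin{proof}
Let $\ell(t)=\log(e^4/t)$. The decreasing function $\psi(t)=(t\,\ell(t)^{3/2}\log\ell(t))^{-1}$ belongs to $L^1\setminus\Lambda$. Take $\Omega$ from Theorem~\ref{T:optimal}, and put $u=r|\xi|$. The multiplier $\int_\T\int_0^1\Omega(\theta)e^{-irt\xi\cdot e_\theta}\,dt\,d\theta$ has modulus at most $u\|\Omega\|_1$. For $u\ge1$, separating the directions with $|\xi\cdot e_\theta|\le u^{-1/2}|\xi|$, we bound it also by
\[
 \int_0^{u^{-1/2}}\Omega^*+2u^{-1/2}\|\Omega\|_1\lesssim\frac1{\ell(1/u)^{1/2}\log\ell(1/u)} .
\]
These bounds are square integrable with respect to $du/u$, so Plancherel's theorem applies.
\end{proof}

Our last result shows that the function $\varphi$ is the right one in \eqref{E:main-M} as well.

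\begin{theorem}\label{T:variable}
Let $U=(0,1)^2$. For every sufficiently small $\delta>0$ there is a function $F$, vanishing for $y\notin U$, such that $F(y,\cdot)$ is the characteristic function of an arc of length at most $\delta$ for each $y\in U$, and
\[
 \|\M F\|_{1,\infty}\gtrsim\varphi(\delta).
\]
\end{theorem}

\begin{proof}
Let $K$ be the largest integer with $\delta\le2^{-K(K+5)}$, and let $\varepsilon=2^{-K-5}$. Then $K\delta\gtrsim\varphi(\delta)$.

We first recall the Perron tree. For $a=\sum_{k=1}^Ka_k2^{-k}$ with $a_k\in\{0,1\}$, consider the strip of slope $a$,
\[
 S_a=\Big\{x:0\le x_2-\sum_ka_k2^{-k}\big(x_1-\tfrac kK\big)<2^{-K}\Big\},
\]
and let $S_a'$ be its middle third. Comparing the first digits at which two slopes differ, we see that the sets $S_a\cap\{2\le x_1<3\}$ are disjoint. They lie in $[2,3)\times[0,4)$. If $\frac{k-1}K\le x_1\le\frac kK$, the digits after the $k$th change the sum by at most $3\cdot2^{-k}/K$, so the vertical section of $\bigcup S_a$ has length at most $6/K+2^{k-K}$. Thus the function $u=\chi_{\{0\le x_1<1\}}\sum_a\chi_{S'_a}$ is supported on a set of area at most $8/K$. Moreover,
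\[
 \int u=\frac13,\qquad\int u^2\lesssim\sum_{a,a'}\frac{4^{-K}}{|a-a'|+2^{-K}}\lesssim K .
\]
Hence the set $Z=\{u\ge K/48\}$, contained in $[0,1)\times[-1,2]$, satisfies $\int_Zu\ge\frac16$ and $|Z|\gtrsim1/K$. Let $\mathbf a=a$ on $S_a\cap\{2\le x_1<3\}$, and $\mathbf a=0$ on the rest of $[2,3)\times[0,4)$. Extend $\mathbf a$ and $Z$ periodically with respect to $\Z\times4\Z$.

We use this configuration at $K$ scales $\ell_1,\dots,\ell_K$, chosen successively. On $U$, put $b_0=0$ and
\[
 P_j(y)=\ell_j^{-1}\big(y_1,\ \varepsilon^{1-j}(y_2-b_{j-1}(y)y_1)\big),\qquad b_j=b_{j-1}+\varepsilon^{j-1}\,\mathbf a\circ P_j .
\]
Each $b_j$ is constant on the pieces of a finite polygonal partition of $U$. Let $J(b)$ be the arc of those $\theta\in(\frac14,\frac34)$ for which $b\le\tan2\pi\theta\le b+\delta$. For $b\in[0,2]$, its length lies between $\delta/(20\pi)$ and $\delta$. Let $\mathbf a_1,\dots,\mathbf a_K$ be independent random variables, each distributed as $\mathbf a$ on a period cell. For $y\in U$ and $0\le j\le K$, let $F_j(y,\cdot)$ be the expectation of the characteristic function of
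\[
 J\Big(b_j(y)+\sum_{j<i\le K}\varepsilon^{i-1}\mathbf a_i\Big).
\]
The required function will be $F=F_K$.

Suppose that $P_j(x)\in Z$, and that $x\in U$ is at distance more than $12\ell_j$ from the boundaries of the pieces belonging to $b_{j-1}$. Up to a period, $P_j(x)$ lies in $S'_a\cap\{0\le x_1<1\}$ for at least $K/48$ values of $a$. Fix one of them, and consider a ray going from $x$ to the right with slope in $b_{j-1}(x)+\varepsilon^{j-1}a+[0,3\varepsilon^j]$. In the coordinates $P_j$ it has slope in $a+[0,3\varepsilon]$. As $9\varepsilon<2^{-K}/3$, it runs through the entire length of $S_a\cap\{2\le x_1<3\}$. On the corresponding part of $U$, the function $F_j(y,\cdot)$ does not depend on $y$, is supported in the directions just described, and has integral $\gtrsim\delta$. Adding the contributions of the different $a$, we obtain $A_{12\ell_j}F_j(x)>cK\delta$ with an absolute $c>0$.

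Let $V_j=\{x\in U:\M F_j(x)>cK\delta\}$. Keep $\ell_1,\dots,\ell_{j-1}$ fixed and let $\ell_j\to0$. By periodicity, the characteristic functions of the sets $\{\mathbf a\circ P_j=a\}$ and $\{P_j\in Z\}$ converge weakly$^*$ in $L^\infty(U)$ to the corresponding mean values. For fixed $x$ and $r$, the number $A_rF_j(x)$ is a finite sum of integrals, over the sets $\{\mathbf a\circ P_j=a\}$, of integrable functions independent of $\ell_j$. Hence $A_rF_j(x)\to A_rF_{j-1}(x)$, and so $|V_{j-1}\setminus V_j|\to0$. By the previous paragraph, also $|\{P_j\in Z\}\setminus V_j|\to0$. We can therefore choose $\ell_j$ so small that
\[
 |U\setminus V_j|\le(1-c'/K)\,|U\setminus V_{j-1}|+K^{-2},
\]
with an absolute $c'>0$. It follows that $|V_K|\ge1-e^{-c'}-K^{-1}\gtrsim1$, and $\|\M F\|_{1,\infty}\gtrsim K\delta$.
\end{proof}

\begin{remark}
Suppose that \eqref{E:main-M} holds with a rearrangement-invariant quasi-Banach lattice $X$ in place of $\Lambda$. Theorem~\ref{T:variable} then shows that $\|\chi_E\|_X\ge c_X\varphi(|E|)$ for all sets $E$ of small measure, with some $c_X>0$. In particular, \eqref{E:main-M} holds with $L(\log L)^\alpha$ in place of $\Lambda$ if and only if $\alpha\ge\frac12$.
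\end{remark}

\end{document}
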